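\documentclass[leqno]{amsart}
\usepackage[text={6in,9in},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\EE}{\mathbb E}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fd}{\mathfrak d}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\bt}{\mathbf t}
\newcommand{\bn}{\bar{\mathbf n}}
\newcommand{\one}{\mathbf 1}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\As}{\mathrm{As}}
\newcommand{\nr}{\operatorname{nr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

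\begin{document}
\title[Twisted triple product $L$-functions]{Depth aspect subconvexity for twisted triple product $L$-functions over cubic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a totally real cubic field and let $\fp$ lie above an odd prime which splits completely in $E$. We prove a subconvexity bound, as $m\to\infty$, for the central value of the degree eight Asai $L$-function of a Hilbert newform of parallel weight two and level $\fp^m\mathfrak m$. The bound comes from a second moment of periods, whose off-diagonal part is an exponential sum over an irreducible lattice.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

Subconvexity for the triple product of three $\mathrm{GL}(2)$ forms was established by Bernstein--Reznikov \cite{BR} in the eigenvalue aspect and by Venkatesh \cite{Ve} in the level aspect. For example, if $f$ and $g$ are fixed and $h$ has level $N$, then
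$$L(\tfrac12,f\otimes g\otimes h)\ll_{f,g}N^{1-\delta}.$$
General levels were treated by Hu \cite{Hu}, joint ramification by Hu--Michel--Nelson \cite{HMN}, and the Weyl exponent was reached in the spectral aspect by Blomer--Jana--Nelson \cite{BJN}. The triple product is the split case of an $L$-function attached to a $\mathrm{GL}(2)$ form over any \'etale cubic algebra. If the algebra is $\Q$ times a quadratic field, this is a $\mathrm{GL}(4)\times\mathrm{GL}(2)$ convolution by \cite{Ra}; see \cite{LQ} for recent work on its moments.

This paper concerns the remaining case, in which the algebra is a field. The $L$-function is then not known in general to be automorphic or to be a Rankin--Selberg convolution, and we know of no subconvexity bound for it in the literature, in any aspect. The proofs in the split case separate one of the three forms from the other two. Over a cubic field there is only one form, so this step is unavailable.

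We obtain a bound in the depth aspect by averaging the square of the period over a short family. The off-diagonal terms, estimated absolutely, return exactly the convexity bound, and the main task is to find cancellation among them.

\subsection{Hilbert modular forms}
Fix a totally real cubic field $E$ with ring of integers $\fo$ and discriminant $d_E$, an odd prime $p$ with $p\fo=\fp_1\fp_2\fp_3$ totally split, and an ideal $\mathfrak m$ prime to $p$. All implied constants may depend on these data. Let $S$ consist of $\infty$ and the primes dividing $p\,d_EN\mathfrak m$.

Let $\pi$ be the cuspidal representation of $\PGL_2(\A_E)$ generated by a newform of weight $(2,2,2)$, trivial character and level
\begin{equation}\label{level}
\fp_1^{m}\fp_3^{m'}\mathfrak m,\qquad 0\le m'\le m/2.
\end{equation}
We write $\pi_j$ for its component at $\fp_j$, and we may assume that $m$ is large. All local components of $\pi$ are tempered \cite{Bl}. Outside $S$ its Hecke eigenvalues satisfy
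\begin{equation}\label{hecke}
\lambda_\pi(\fl)^2-\lambda_\pi(\fl^2)=1.
\end{equation}

\subsection{Twisted triple products and periods}
The twisted triple product $L(s,\pi,\As)$ is the Euler product of degree eight over $\Q$ attached to the tensor induction of $\pi$ (see \cite{Ga}, \cite{PSR}). Its factor at $p$ is $L(s,\pi_1\otimes\pi_2\otimes\pi_3)$. Its conductor is $\mathcal Q\asymp p^{4m}$, and the convexity bound is
$$L(\tfrac12,\pi,\As)\ll_\varepsilon\mathcal Q^{1/4+\varepsilon}.$$

For a quaternion algebra $B$ over $\Q$, let $H=B^\times/\Q^\times$ and $G=(B\otimes E)^\times/E^\times$, viewed as groups over $\Q$. For a function $\varphi$ on $[G]=G(\Q)\backslash G(\A)$ put $\mathcal P(\varphi)=\int_{[H]}\varphi$. We may assume that $L(\frac12,\pi,\As)\ne0$. By Prasad--Schulze-Pillot \cite[Theorem 1.1]{PSP}, there is then a $B$ such that $\pi$ has a Jacquet--Langlands transfer $\pi^B$ to $G$ on which $\mathcal P\neq0$. This $B$ is split at $p$ and outside $S$, so it lies in a fixed finite set. It is definite because the weights are balanced \cite{Pr}.

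Ichino's formula \cite[Theorem 1.1]{Ic} states that for a unit vector $\varphi=\otimes\varphi_v$ in $\pi^B$,
\begin{equation}\label{ichino}
|\mathcal P(\varphi)|^2=c\,\frac{L^S(\frac12,\pi,\As)}{L^S(1,\pi,\mathrm{Ad})}\prod_{v\in S}I_v(\varphi_v),\qquad
I_v(\varphi_v)=\int_{H(\Q_v)}\langle h\varphi_v,\varphi_v\rangle\,dh,
\end{equation}
where the $\varphi_v$ are unit vectors and $c>0$ does not depend on $\pi$. By temperedness the Euler factors at the primes in $S$ are $\asymp1$, and $L^S(1,\pi,\mathrm{Ad})\ll\mathcal Q^\varepsilon$.

\subsection{Main results}
Let $K=\SL_2(\Z_p)$, let $K(j)$ be its principal congruence subgroup of level $p^j$, and let $\psi$ be an unramified character of $\Q_p$. Fix a non-zero $\kappa\in\Z_p$ and put
$$\bt(\tau)=\exp\mat0{\kappa\tau}{\tau}0,\qquad \bn(s)=\mat10s1 .$$
For a large integer $r$ set $n=2r$ and $T=p^n$. Let $J=J_1\times J_2\times J_3$, where
$$J_1=\bt(p\Z_p)K(r),\qquad
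J_2=\begin{pmatrix}1+p\Z_p&p^{1-n}\Z_p\\p^n\Z_p&1+p\Z_p\end{pmatrix}\cap\SL_2(\Q_p),\qquad
J_3=\bn(p\Z_p)K(r).$$
This group embeds in $G(\Q_p)=\PGL_2(\Q_p)^3$ and has volume $\asymp T^{-2}$. We consider characters $\chi$ of $J$ which are trivial on $J_2$ and on $\bn(p\Z_p)\subset J_3$, and which satisfy
\begin{equation}\label{chi}
\chi(\bt(\tau))=\psi(\lambda\tau),\qquad|\lambda|\asymp T,
\end{equation}
on $J_1$. Fix a compact open subgroup $\mathcal U\subset G(\A^p)$ which contains $G(\mathbb R)$ and is maximal outside $S$. Let $\mathcal F$ be an orthonormal Hecke eigenbasis of the functions on $[G]/\mathcal U$ which transform under $J$ by $\chi$.

\begin{theorem}[Second Moment]\label{thm1}
There are absolute constants $C,\delta_1>0$ with the following property. Let $1\le L\le T$, let $\mathcal L$ be a set of degree one primes of $E$ outside $S$ with distinct norms at most $L$, and let $|x_\fl|,|y_\fl|\le1$. Then
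$$\sum_{\varphi\in\mathcal F}\Big|\sum_{\fl\in\mathcal L}\big(x_\fl\lambda_\varphi(\fl)+y_\fl\lambda_\varphi(\fl^2)\big)\Big|^2|\mathcal P(\varphi)|^2\ll L+L^CT^{-\delta_1}.$$
\end{theorem}

For the vector in $\pi^B$ that we shall use, convexity amounts to $\mathcal P(\varphi)\ll T^\varepsilon$. Any power saving in the second term therefore suffices.

\begin{corollary}[Subconvexity]
There is an absolute constant $\delta>0$ such that every newform over $E$ of weight $(2,2,2)$, trivial character and level \eqref{level} satisfies
$$L(\tfrac12,\pi,\As)\ll_{E,p,\mathfrak m}\mathcal Q^{1/4-\delta}.$$
\end{corollary}
\begin{proof}
Take $r=\lceil m/4\rceil$, so that $T^2\asymp\mathcal Q^{1/4}$. By Lemma~\ref{vector} below and \eqref{ichino}, we may arrange that $\mathcal F$ contains a vector $\varphi\in\pi^B$ with $L(\frac12,\pi,\As)\ll T^{2+\varepsilon}|\mathcal P(\varphi)|^2$. By \eqref{hecke} the sum over $\fl$ can be made $\gg L/\log L$ at $\varphi$, as in \cite{DFI}. Hence
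$$L(\tfrac12,\pi,\As)\ll T^{2+\varepsilon}(L^{-1}+L^{C}T^{-\delta_1}),$$
and we choose $L$ to be a small power of $T$.
\end{proof}

\begin{remark}
The exponent $\delta$ is very small and we have not computed it. The argument needs $p$ to be fixed, and it gives nothing for prime level.
\end{remark}

The cancellation behind Theorem~\ref{thm1} is a general property of irreducible lattices. Let $\Gamma$ be a fixed torsion-free congruence subgroup of the norm one group of $B\otimes E$, with no condition at $\fp_2$. Through the places $\fp_1,\fp_2,\fp_3$ it is a cocompact lattice in $\mathbb G=K\times\SL_2(\Q_p)\times K$. Let $\cK=K\times K$ be the product of the two outer factors, and let $\mathfrak U$ be its algebra of left invariant differential operators over $\Q_p$. For $D\in\mathfrak U$ put $\|D\|=\sup_P|(DP)(1)|$, where $P$ runs over polynomials in the matrix entries with coefficients in $\Z_p$.

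Let $\cB\subset\cK$ be a ball of radius $\varrho<1$, identified with $\Z_p^6$ by translating and rescaling. We call a function $\Phi$ on $\cB$ \emph{$(d,d')$-nondegenerate} if it is a convergent power series with coefficients in $\Z_p$ and the following holds. For every $g\in\cB$ and every $D\in\mathfrak U$ of order at most $d$, there are $D',D''\in\mathfrak U$ of order at most $d'$ and norm at most $1$, with $D'$ killing constants, such that
\begin{equation}\label{nondeg}
|(D'DD''\Phi)(g)|\ge\varrho\|D\|.
\end{equation}

\begin{theorem}[Exponential Sums]\label{thm2}
There is an absolute constant $d$, and for each $d'$ there is an $\eta>0$, with the following property. Let $\Phi$ be $(d,d')$-nondegenerate on a ball $\cB$ of radius $\varrho\ge T^{-\eta}$, let $|\lambda|\asymp T$, and put $W=\one_\cB\,\psi(\lambda\Phi)$. Then, uniformly in $\gamma_0\in\mathbb G$,
$$\sum_{\gamma\in\gamma_0\Gamma}\int_K\int_K\one_{J_2}(k^{-1}\gamma_2k')\,W(k^{-1}\gamma_1k',k^{-1}\gamma_3k')\,dk\,dk'\ll T^{-\eta}.$$
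\end{theorem}

The trivial bound here is $O(1)$. The sum has about $T^2$ terms while $\cK$ has about $T^6$ classes modulo $p^n$, so the spectral gap cannot be applied directly.

The use of microlocalized vectors in an amplified relative trace formula follows Nelson \cite{Ne}, Marshall \cite{Ma} and Hu--Nelson \cite{HN}, who treat unitary groups and bound the off-diagonal terms absolutely. Ternary Gram matrices enter as in Gross--Kudla \cite{GK}. The proof of Theorem~\ref{thm2} adapts Vinogradov's device of matching power sums \cite[\S8.5]{IK}, and it cuts words of $\Gamma$ into blocks as Bourgain--Dyatlov \cite{BD} do for Schottky groups.

\section{Preliminaries}

\subsection{Test vectors}
We first record a local computation (compare \cite[Lemma 3.4.2]{MV}). Let $\ell$ be a prime, $\mu$ a unitary character of $\Q_\ell^\times$, and $\sigma$ a tempered representation of $\PGL_2$ over a quadratic \'etale algebra. Let $v_n$ be the unit vector in the principal series of $\mu$ which restricts on $\bn(\Q_\ell)$ to a multiple of the characteristic function of $\ell^n\Z_\ell$. Let $W$ be a compactly supported function in the Kirillov model of $\sigma$ which is fixed by $\bn(\ell^n\Z_\ell)$. Then, for a fixed invertible element $\iota$ of trace zero,
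\begin{equation}\label{local}
I_\ell(v_n\otimes W)\asymp\ell^{-n}\iint\mu(y)|y|^{1/2}\big\langle\mat y{yx}01W,W\big\rangle\,dx\,d^\times y
\asymp\ell^{-n}\Big|\int_{\Q_\ell^\times} W(\iota y)\mu(y)|y|^{-1/2}d^\times y\Big|^2.
\end{equation}
The first step uses the Bruhat decomposition and the second is Fourier inversion in $x$.

\begin{lemma}\label{vector}
Let $r=\lceil m/4\rceil$. For a suitable fixed $\mathcal U$, some $\kappa$ in a fixed finite set and some $\chi$ as in \eqref{chi}, there is a unit vector $\varphi=\otimes\varphi_v\in\pi^B$ which is fixed by $\mathcal U$, transforms under $J$ by $\chi$, and satisfies $\prod_{v\in S}I_v(\varphi_v)\gg T^{-2}$.
\end{lemma}
\begin{proof}
Choose $y_0\in\Q_p$ with $|y_0|=T$. In the Kirillov models of $\pi_1$ and $\pi_3$, let $W_1$ and $W_3$ be the normalized characteristic functions of $y_0(1+p^r\Z_p)$ and $-y_0(1+p^r\Z_p)$. They involve only characters of conductor at most $p^r$. The twist of $\pi_1$ by such a character has conductor $p^m$ and trivial $L$-factor. For the twist of $\pi_3$, the conductor exponent and the degree of the $L$-factor add up to at most $n$. By the local functional equation, the Weyl element sends $W_1$ to a function supported on $|y|=p^{m-n}\le T$, and $W_3$ to one supported on $|y|\le1$. Thus both vectors are fixed by $K(n)$, and $W_3$ is fixed by $\bn(\Z_p)$.

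Each $W_j$ spans an eigenspace of the upper triangular subgroup of $K(r)$. Since $K(r)/K(n)$ is abelian, each is an eigenvector of $K(r)$. On $W_1$ the matrix $\mat abcd$ acts by $\psi(y_0(b+\kappa c))$ for some $\kappa$ with $|\kappa y_0|=p^{m-n}$. Multiplying $y_0$ by a unit multiplies $\kappa$ by its inverse square, so we may take $\kappa$ from a finite set. The group $\bt(p\Z_p)$ fixes this character of $K(r)$, so it acts on $W_1$ by a character $\psi(\lambda\tau)$. Restricting to $\tau\in p^r\Z_p$ shows that $|\lambda|=p^{m-n}\asymp T$. Since $\pi_2$ is unramified, its vector $v_n$ is fixed by $J_2$. Now \eqref{local} gives $I_p(W_1\otimes v_n\otimes W_3)\asymp T^{-2}$.

At infinity $\pi^B$ is trivial. At a prime $\ell\ne p$ in $S$ we know that $I_\ell$ is not identically zero on $\pi^B_\ell$. The tempered representations of bounded conductor form finitely many compact families, obtained by unramified twists of the inducing characters, and $I_\ell$ varies continuously in each. By compactness it suffices to show that if $I_\ell\ne0$ on one member of a family, then $I_\ell\ne0$ on all members.

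If the family is induced at a place of degree one, this follows from \eqref{local}. Otherwise the family is a single representation, or it is induced at exactly one place, of degree two or three. In the latter case $H(\Q_\ell)$ has an orbit of full measure on the projective line at that place, with compact stabilizer. Unfolding along this orbit shows that $I_\ell\ne0$ exactly when the inducing representation has a non-zero vector fixed by the stabilizer. Unramified twists do not affect this condition.
\end{proof}

\subsection{Gram matrices, sublevel sets and equidistribution}
Fix a maximal order $\cO\subset B$ with $\cO\otimes\Z_p=M_2(\Z_p)$. Write $\nr$ for the reduced norm and $\langle x,y\rangle=\operatorname{tr}(\bar xy)$. The next lemma is a version of Linnik's basic lemma.

\begin{lemma}\label{gram}
Let $\mathbf T$ be a positive definite integer matrix, and let $R(\mathbf T)$ be the number of tuples in $\cO$ with Gram matrix $\mathbf T$.
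\begin{enumerate}
\item If $\mathbf T$ has size two, then $R(\mathbf T)\ll(\det\mathbf T)^{1/2+\varepsilon}$.
\item If $\mathbf T$ has size three and its entries have greatest common divisor $c$, then $R(\mathbf T)\ll q\,c^2(\det\mathbf T)^\varepsilon$ for some integer $q\geq1$ such that $q^3$ divides $\det\mathbf T$ and $q^2$ divides the quadratic form given by the adjugate of $\mathbf T$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may take $\mathbf T$ reduced. The element $z=\bar x_1x_2$ has known trace and norm. By the standard bound for ternary forms, there are $\ll(\det\mathbf T/e^2)^{1/2+\varepsilon}$ choices of $z$ whose largest rational integer divisor is $e$. Each has $\ll e(\det\mathbf T)^\varepsilon$ factorizations with the given norms.

(2) Fix one triple $(x_i)$. The products $\bar x_ix_j$ and $1$ span an order $\mathcal R$ of reduced discriminant $\frac12\det\mathbf T$ (see \cite[Chapter 22]{Vo}). Let $q$ be the largest integer such that $\mathcal R\subset\Z+q\cO'$ for some maximal order $\cO'$. Then $q^3\mid\det\mathbf T$. The adjugate form is the norm form on the span of the elements $\bar x_ix_j-\bar x_jx_i\in q\cO'$, so it is divisible by $q^2$.

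At a split prime $\ell$, the maximal orders containing $\mathcal R$ are the vertices within distance $v_\ell(q)$ of a path in the tree \cite[\S5]{AC}. The path has length at most $v_\ell(\det\mathbf T)$. So $\mathcal R$ lies in $\ll q(\det\mathbf T)^\varepsilon$ maximal orders.

By Witt's theorem any other triple is $(b_1x_ib_2^{-1})$ with $\nr b_1=\nr b_2$. Then $b_2^{-1}\cO b_2\supset\mathcal R$, which leaves $\ll q(\det\mathbf T)^\varepsilon$ choices for $b_2$ modulo scalars. Given $b_2$, the triple is determined up to $O(1)$ possibilities by the right ideal it generates. This ideal has reduced norm dividing $c$, so there are $\ll c^2$ choices for it.
\end{proof}

\begin{lemma}\label{sublevel}
Let $P$ be a convergent power series over $\Z_p$ in $k$ variables whose reduction modulo $p$ is non-zero of degree at most $N$. Then $\vol\{x\in\Z_p^k:|P(x)|\le\rho\}\ll_{k,N}\rho^{c}$ with $c=c(k,N)>0$. For quadratic polynomials one may take $c=1/2$.
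\end{lemma}
\begin{proof}
After a measure preserving substitution $x_i\mapsto x_i+x_k^{e_i}$ for $i<k$, Weierstrass preparation writes $P$ as a unit times a monic polynomial in $x_k$ of bounded degree. For a quadratic polynomial a linear substitution suffices, and the degree is at most two.
\end{proof}

For even $l\geq0$ put $h_l=\operatorname{diag}(p^{-l/2},p^{l/2})$.

\begin{lemma}\label{mix}
There are absolute constants $C,\vartheta>0$ such that, for every function $f$ on $\mathbb G/\Gamma$ which is bounded by $1$ and left invariant under $K(j)^3$, and for every $\gamma_0\in\mathbb G$,
$$\int_Kf\big((k^{-1},h_l^{-1}k^{-1},k^{-1})\gamma_0\big)\,dk=\int_{\mathbb G/\Gamma}f+O(p^{Cj-\vartheta l}).$$
Both measures are probability measures.
\end{lemma}
\begin{proof}
The function $g\mapsto f((1,h_l^{-1},1)g)$ is left invariant under the elements of $K(j)^3$ with upper triangular middle component. So the integral is unchanged if the diagonal copy of $K$ is replaced by the open subgroup $K(j)^3K$. It is therefore a matrix coefficient of $h_l$ between two $K(j)$-fixed vectors of norm $p^{O(j)}$. By strong approximation only the constants are fixed by the middle factor of $\mathbb G$. On their orthogonal complement, matrix coefficients decay at a uniform exponential rate, by the Jacquet--Langlands correspondence and the Gelbart--Jacquet bound \cite{GJ}.
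\end{proof}

\section{Initial reduction of the second moment}

From now on $C$ denotes an absolute constant which may change from line to line, and $X\lesssim Y$ means $X\ll_\varepsilon T^\varepsilon L^CY$.

Let $\mathcal A$ be the element of the Hecke algebra of level $\mathcal U$ which defines the amplifier in Theorem~\ref{thm1}, and let $f^p=\mathcal A*\mathcal A^*$. This function is $O(L^C)$ and is supported on $O(L^C)$ cosets of $\mathcal U$. For a function $f$ on $G(\Q_p)$ put
$$\Sigma(f)=\int_{[H]}\int_{[H]}\sum_{\gamma\in G(\Q)}(f^p\otimes f)(x^{-1}\gamma y)\,dx\,dy.$$
The quotient $[G]$ is compact, and by the spectral expansion of the kernel the moment in Theorem~\ref{thm1} equals $\Sigma(f_p)$ with $f_p=\vol(J)^{-1}\bar\chi\,\one_J$. By finiteness of the class number and weak approximation,
\begin{equation}\label{unfold}
\Sigma(f)=\sum_{x,y}c_xc_y\sum_{\gamma\in G(\Q)}f^p(x^{-1}\gamma y)\int_K\int_Kf(k^{-1}\gamma k')\,dk\,dk',
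\end{equation}
where $x,y$ run over a fixed finite subset of $H(\A^p)$ and the $c_x$ are positive constants. Define $\Sigma'(f)$ in the same way, but with $|f^p|$ in place of $f^p$ and with the terms $\gamma\in H(\Q)$ omitted. Note that $\Sigma'(f)$ is unchanged when $f$ is conjugated by $H(\Q_p)$.

The diagonal terms $\gamma\in H(\Q)$ contribute $\ll\int_{H(\A)}|f^p\otimes f_p|$ in absolute value. The factor at $p$ is $O(1)$, because $J\cap H(\Q_p)$ has volume $\asymp T^{-2}$. Above the norm of each $\fl\in\mathcal L$ there is a second prime, at which $f^p$ is supported on the maximal compact subgroup. So outside $S$ the support of $f^p$ meets $H$ only in its maximal compact subgroup, and the diagonal is $\ll f^p(1)\ll L$.

Write the elements of $J$ as $(\bt(\tau)z_1,g_2,\bn(s)z_3)$ with $z_1,z_3\in K(r)$. If $\cE\subset(p\Z_p)^2$ is a union of balls of radius at least $p^{-r}$, let $J^\cE$ be the part of $J$ where $(\tau,s)\in\cE$. We have shown the following.

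\begin{lemma}\label{reduce}
The moment in Theorem~\ref{thm1} is
$$\ll L+|\Sigma(f_p\one_{J\smallsetminus J^\cE})|+\Sigma'(T^2\one_{J^\cE}).$$
\end{lemma}

\section{Reduction to exponential sums}

We now choose $\cE$ so that Theorem~\ref{thm2} applies to the middle term. Let $\mathsf B$ be the upper triangular subgroup of $K(1)$. For $z\in K(r)^2$ define
$$\Xi_z:\mathsf B^2\times(p\Z_p)^2\to\cK,\qquad\Xi_z(\beta,\beta',\tau,s)=(\beta\,\bt(\tau)z_1\beta',\ \beta\,\bn(s)z_3\beta').$$
On pairs $g_j=\mat{a_j}{b_j}{c_j}{d_j}$, $j=1,3$, the functions
$$X=c_1/c_3,\qquad Y^2=(a_1-Xa_3)(d_1-Xd_3)$$
are invariant under $\mathsf B\times\mathsf B$. Write $\bt(\tau)=\mat a{\kappa c}ca$. At $\Xi_1(\beta,\beta',\tau,s)$ we have $X=c/s$, and we may take $Y=a-X$. These are independent functions of $(\tau,s)$. When $csY\ne0$ the stabilizer in $\mathsf B\times\mathsf B$ is trivial, since it must fix three distinct points of the projective line. Hence the Jacobian of $\Xi_1$ is, up to a unit, a non-zero polynomial function $\Delta$ of $a,c,s$.

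Near a point with $csY\Delta\ne0$, let $\Phi$ be the $\tau$-coordinate of the local inverse of $\Xi_1$. Thus $\Phi=h(X+Y)$, where $h'(a)^{-2}=\kappa(a^2-1)$.

\begin{lemma}\label{inject}
Let $g$ be the image of such a point and let $D\in\mathfrak U$. If $(D'DD''\Phi)(g)=0$ for all $D',D''\in\mathfrak U$ with $D'$ killing constants, then $D=0$.
\end{lemma}
\begin{proof}
These $D$ form a two-sided ideal. A non-zero ideal in the enveloping algebra of a semisimple Lie algebra contains a non-zero central element \cite[4.2.2]{Di}. So if the lemma fails, there is a non-zero polynomial $P$ in the two Casimir operators such that $P(\Omega_1,\Omega_3)\Phi$ is constant near $g$. After multiplying by $\Omega_1$ we may assume that $P(0,0)=0$.

In the coordinates $x=a/c$, $x'=d/c$, $c$ on $\SL_2$, the Casimir operator is $(c\partial_c)^2+2c\partial_c-4c^{-2}\partial_x\partial_{x'}$. Since $Y^2=c_1^2(x_1-x_3)(x_1'-x_3')$, on functions of $X$ and $Y$ we get
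\begin{align*}
\Omega_1&=(X\partial_X+Y\partial_Y)^2+2(X\partial_X+Y\partial_Y)-Y^{-2}(Y\partial_Y)^2,\\
\Omega_3&=(X\partial_X)^2-2X\partial_X-X^2Y^{-2}(Y\partial_Y)^2.
\end{align*}
Therefore $P(\Omega_1,\Omega_3)\Phi$ is $h'(X+Y)$ times a rational function. As $h'$ is not rational, it can be constant only if this rational function is zero.

To see that it is not zero, expand $h(X+Y)$ formally in powers of $Y$. The even powers never produce negative exponents. If $P_N$ is the top homogeneous part of $P$, of degree $N\geq1$, then the lowest order term of the result comes from $h'(X)Y$ and equals
$$(-1)^N\prod_{i=0}^{N-1}(1-2i)^2\cdot P_N(1,X^2)\,h'(X)\,Y^{1-2N}\neq0.\qedhere$$
\end{proof}

\begin{lemma}\label{generic}
There are absolute constants $0<c_0\le1$ and $0<\eta_0\le1/10$, and a union $\cE$ of $O(\rho^{c_0-2})$ balls of radius $\rho\asymp T^{-\eta_0}$, such that $\Sigma(f_p\one_{J\smallsetminus J^\cE})\lesssim T^{-\eta_0}$.
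\end{lemma}
\begin{proof}
Take $d$ from Theorem~\ref{thm2}. Form the matrix of values $(D'DD''\Phi)(\Xi_1(1,1,\tau,s))$. Its rows are indexed by a basis of the $D$ of order at most $d$, and its columns by bases of the $D',D''$ allowed in \eqref{nondeg}. Its entries are polynomials in $a,c,s$ divided by powers of $\Delta$. By Lemma~\ref{inject} the rows are generically independent once $d'$ is large. Over $\overline\Q_p$ a diagonal conjugation reduces this statement to the case $\kappa=1$, which is defined over $\Q$. So $d'$ is absolute. Let $\eta$ be the corresponding constant in Theorem~\ref{thm2}.

Let $R$ be $\Delta$ times the numerator of a non-zero maximal minor, scaled to have coefficients in $\Z_p$. For a power $\rho$ of $1/p$ put $\cE=\{|R|\le\rho\}$. Lemma~\ref{sublevel}, applied to the norm of $R$ down to $\Q_p[c,s]$, shows that $\cE$ consists of $O(\rho^{c_0-2})$ balls of radius $\rho$.

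Outside $\cE$, the Jacobian is $\gg\rho$ and \eqref{nondeg} holds with $\varrho=\rho^{O(1)}$. This remains true for all $\beta,\beta'$, because conjugation by $\cK$ preserves orders and norms in $\mathfrak U$. If $\rho$ is a small enough power of $1/T$, it also remains true for $\Xi_z$, because $\Xi_z\equiv\Xi_1\bmod p^r$ as a power series.

Since $\mathsf B\subset J_2$, we may average the part of the test function at $\fp_1,\fp_3$ over $\mathsf B\times\mathsf B$ without changing \eqref{unfold}. The result is the mean over $z$ of $\bar\chi(z)$ times the density of the image under $\Xi_z$ of
$$\one_{(\tau,s)\notin\cE}\,\psi(-\lambda\tau)\,d\beta\,d\beta'\,d\tau\,ds.$$
By Hensel's lemma this density is a linear combination of $\rho^{-O(1)}$ functions $\one_\cB\,\psi(-\lambda\Phi)$ with coefficients $\ll\rho^{-O(1)}$. Here each $\cB$ has radius $\rho^{O(1)}$, and each $\Phi$ is the $\tau$-coordinate of a local inverse of $\Xi_z$, so it is $(d,d')$-nondegenerate.

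Finally, for a small enough fixed $\Gamma$, the lifts to $\mathbb G$ of the elements $\gamma$ contributing to \eqref{unfold} lie in $O(L^C)$ cosets $\gamma_0\Gamma$, and $f^p(x^{-1}\gamma y)$ is constant on each. Theorem~\ref{thm2} gives the bound $L^C\rho^{-O(1)}T^{-\eta}$. The lemma follows on taking $\rho\asymp T^{-\eta_0}$ with $\eta_0$ small.
\end{proof}

\section{Proof of Theorem 1}

It remains to bound $\Sigma'(T^2\one_{J^\cE})$. The set $\cE$ is small, but it contains the points where the orbital integrals are largest. For $g\in\SL_2(\Q_p)^3$ we use the invariants
$$u_1=\langle g_2,g_3\rangle,\quad u_2=\langle g_1,g_3\rangle,\quad u_3=\langle g_1,g_2\rangle,\quad F=u_1^2+u_2^2+u_3^2-u_1u_2u_3-4.$$
The Gram determinant of $g$ is $-2F$. Put $U=\max(1,|u_1|,|u_3|)$ and $\Theta=|F|$. Let $J_\alpha$ be the part of $J$ where $\max(|c_1|,T^{-1/2})=\alpha$.

\subsection{Treatment of the orbital integrals}
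The invariants and $\alpha$ are unchanged under left multiplication by $J\cap H(\Q_p)$. So, under Haar probability measure on $J$, they have the same distribution as on the triples
$$g_1=\begin{pmatrix}h+w&b'\\c&h-w\end{pmatrix},\qquad g_2=\begin{pmatrix}x&b\\0&1/x\end{pmatrix},\qquad g_3=\bn(s)$$
in $J$. Here $|w|,|b'-\kappa c|\le T^{-1/2}$ and $|b|<T$, and the measure is $\asymp dx\,dw\,dc\,db'\,db\,ds$. With $y=x-1/x$ we have
\begin{equation}\label{us}
u_1=x+1/x-bs,\qquad u_2=2h-b's,\qquad u_3=h(x+1/x)-wy-bc.
\end{equation}
In particular, on $J_\alpha$,
\begin{equation}\label{support}
U\le T,\qquad|u_3|\le T\alpha,\qquad|u_2-2|\le\alpha,\qquad\text{and}\quad|u_2-2|\le\alpha^2\ \text{ if }|u_1|=|u_3|>1.
\end{equation}

\begin{lemma}\label{orbital}
Let $J'$ be a conjugate of $J_\alpha$ by an element of $H(\Q_p)$ of norm $T^{O(1)}$. Let $\gamma\in\SL_2(\Q_p)^3$ satisfy $|u_1^2-4|\ge T^{-O(1)}$. Then
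\begin{equation}\label{weight}
T^2\int_K\int_K\one_{J'}(k^{-1}\gamma k')\,dk\,dk'\ll\frac{T^\varepsilon}{T\alpha\max\big(\Theta^{1/2},\,T^{-1/2}|u_1^2-4|^{1/2}\big)}.
\end{equation}
\end{lemma}
\begin{proof}
Assume that the left side is non-zero. Both sides are constant on a neighbourhood of $\gamma$ of volume $T^{-O(1)}$. By moving $\gamma$ within it we may assume that $F\ne0$, and we may ignore any given subset of $J_\alpha$ whose volume is a sufficiently large power of $1/T$.

When $F\ne0$, the triples with given invariants form a simply transitive orbit of $\mathrm{SO}(M_2,\det)$. Haar measure on $\SL_2^3$ is $du$ times a fixed Haar measure on these orbits. Indeed, a linear substitution $A$ of three vectors in a four-dimensional space multiplies both Lebesgue measure and the measure on Gram matrices by $|\det A|^4$. So the left side of \eqref{weight} is $\ll$ the probability density of $u$ coming from $J_\alpha$.

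Eliminating $b,b',s$ from \eqref{us} by means of $b'c=h^2-w^2-1$ gives
$$P(h):=(2h-u_2)\big(h(x+1/x)-wy-u_3\big)+(h^2-w^2-1)(u_1-x-1/x)=0.$$
This quadratic in $h$ has discriminant
$$Q(w,y)=4F+4(u_1^2-4)w^2-4(u_1u_2-2u_3)wy+(u_2^2-4)y^2.$$
For fixed $x,w,c$ we have $du=|cP'(h)|\,db'\,db\,ds$, and $|P'(h)|=|Q|^{1/2}$. As a function of the triple, $P'(h)=2bc+(x+1/x)b's-2hbs$ is not identically zero. By Lemma~\ref{sublevel} and the first paragraph, we may therefore assume that $|c|,|Q|\ge T^{-O(1)}$. The density is then
$$\ll\iint\frac{dw\,dy}{|Q(w,y)|^{1/2}}\sum_{P(h)=0}\int_{|h^2-w^2-1-\kappa c^2|\le T^{-1/2}|c|}\frac{dc}{|c|}.$$
The inner integral is $\ll T^{-1/2+\varepsilon}/\alpha$. On $|w|\le T^{-1/2}$, $|y|\le1$, the polynomial $Q$ has Gauss norm $\|Q\|\ge\max(\Theta,T^{-1}|u_1^2-4|)$. By Lemma~\ref{sublevel} the outer integral is $\ll T^{-1/2+\varepsilon}\|Q\|^{-1/2}$, and \eqref{weight} follows.
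\end{proof}

We call the right side of \eqref{weight} the \emph{weight} of $\gamma$. Split $J^\cE$ into $O(n^3)$ pieces according to $\alpha$, $U$ and $\max(1,|b_2|)$. On $J$ we have $u_1\equiv-b_2c_3$ and $u_3\equiv-b_2c_1$ modulo $\Z_p$. So after conjugating a piece by $\operatorname{diag}(p^j,1)$ with $p^j=\max(1,|b_2|)/U$, its elements satisfy
\begin{equation}\label{frame}
g_1,g_3\in K,\qquad\|g_2\|=U.
\end{equation}
We apply \eqref{unfold} to the conjugated piece. We must then sum the weights of the contributing $\gamma\notin H(\Q)$, all of which satisfy \eqref{support} and \eqref{frame}.

By finiteness of the class group and the unit theorem, such a $\gamma$ has a representative in $\cO\otimes\fo$ whose reduced norm $\nu$ has the following properties. It is a unit at $\fp_1$ and $\fp_3$, it has absolute value $U^{-2}$ at $\fp_2$, and its conjugates are all $\asymp Z^2$ with $Z^6\lesssim U^2$. There are $\lesssim1$ choices for $\nu$ and for square roots of its images $\nu_j$ at the $\fp_j$, and we fix them.

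Write $\gamma=\sum x_i\omega_i$ in a basis of $\fo$, with $x_i\in\cO$, and let $\mathbf T$ be the Gram matrix of the $x_i$. The matrix $\mathbf T$ is determined by $\nu$ and by $t=\langle\gamma',\gamma''\rangle\in\fo$, where the primes denote the other two conjugates. The image of $t$ at $\fp_k$ is $u_k\sqrt{\nu_i}\sqrt{\nu_j}$, where $\{i,j,k\}=\{1,2,3\}$. Moreover
\begin{equation}\label{det}
d_E\det\mathbf T=-2F\,N(\nu).
\end{equation}
Put $\fd=t^2-4\nu'\nu''\in\fo$. Since $B$ is definite, $\fd$ vanishes only when the conjugates of $\gamma$ are proportional, that is, when $\gamma\in H(\Q)$. Hence $0<|N\fd|\lesssim U^4$, and the product formula gives
\begin{equation}\label{product}
|u_1^2-4|\,|u_2^2-4|\,|u_3^2-4|\gtrsim1.
\end{equation}
In particular Lemma~\ref{orbital} applies. If $U=1$, there are $\lesssim1$ elements $\gamma$, and by \eqref{support} and \eqref{product} each has weight $\lesssim T^{-1/2}$. From now on $U>1$.

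\subsection{Treatment of the terms with $F\ne0$}
Fix also $\Theta$. The greatest common divisor of the entries of $\mathbf T$ divides $2\nu$, so it is $\lesssim1$. The integer $q$ of Lemma~\ref{gram} satisfies $q^2\mid\fd$. It is prime to $p$, because $\fd$ is a unit at $\fp_1$ or at $\fp_3$. By \eqref{det} the part of $\det\mathbf T$ prime to $p$ is $\lesssim\Theta$, so $q^3\lesssim\Theta$. In particular only $O(n)$ values of $\Theta$ occur.

Given $q$, the condition $q^2\mid\fd$ confines $t$ to $\lesssim1$ classes modulo $q^2$. Suppose that $u$ lies in a box, by which we mean a product of three discs, of volume $V$. Then $t$ is further confined to one class modulo an ideal above $p$ of norm at least $U^2/V$. The conjugates of $t$ are $\ll Z^2$, so the number of possible $t$ is
\begin{equation}\label{box}
\lesssim1+V/q^6.
\end{equation}
By Lemma~\ref{gram}, the number of $\gamma$ with $u$ in the box is therefore
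\begin{equation}\label{count}
\lesssim\sum_{q^3\lesssim\Theta}q(1+V/q^6)\lesssim V+\Theta^{2/3}.
\end{equation}
The term $\Theta^{2/3}$, multiplied by the weight, is $\lesssim\Theta^{1/6}/(T\alpha)\le T^{-1/6}$. We now distinguish three cases.

If $|u_1|\ne|u_3|$, then $\Theta=U^2$, and \eqref{support} gives a box with $V=U\min(U,T\alpha)\alpha$. If $|u_1|=|u_3|$ and $\Theta\ge U^2\alpha^2$, then $U\le T\alpha$ and we may take $V=U^2\alpha^2$. In both cases the total weight is
\begin{equation}\label{large}
\lesssim\min(U/T,\alpha)+T^{-1/6}.
\end{equation}

Suppose finally that $|u_1|=|u_3|$ and $\Theta<U^2\alpha^2$. We use the identities
$$F=(u_1-u_3)^2-(u_2-2)(u_1u_3-u_2-2),\qquad u_2=\frac{u_1}{u_3}+\frac{u_3}{u_1}+\frac{u_2^2-4-F}{u_1u_3}.$$
The first gives $|u_1-u_3|\le U\alpha$. For a given $q$ put $\omega=\min(1,q^2U^{-2/3})$, and cover the pairs $(u_1,u_3)$ by $\ll\omega^{-1}+\alpha\omega^{-2}$ squares of side $U\omega$. On each square the second identity determines $u_2$ to within $\max(\omega,\Theta/U^2)$. By \eqref{box} the number of $\gamma$ is
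$$\lesssim\sum_{q^3\lesssim\Theta}q\,(\omega^{-1}+\alpha\omega^{-2})\Big(1+\frac{\omega^2\Theta}{q^6}\Big)\lesssim\Theta^{2/3}+\big(U^{2/3}+\alpha U^{4/3}\big)+\Theta\big(U^{-2/3}+\alpha\big).$$
For the first bracket we bound the weight by $T^{-1/2+\varepsilon}(\alpha U)^{-1}$. By \eqref{support} and \eqref{product} we have $U^4\alpha^2\gtrsim1$, so this bracket contributes $\lesssim T^{-1/2}(\alpha^{-5/6}+U^{1/3})$. For the other terms we bound the weight by $T^\varepsilon(T\alpha\Theta^{1/2})^{-1}$. The total is
\begin{equation}\label{small}
\lesssim\Theta^{1/2}/T+T^{-1/12}.
\end{equation}

Put $\sigma=\alpha\Theta^{1/2}/T\le1$. In the first two cases $\sigma\ge\alpha^2U/T$, and in the third $\Theta^{1/2}/T\le\alpha$. So both \eqref{large} and \eqref{small} are $\lesssim\sigma^{1/3}+T^{-1/12}$.

So far we have not used $\cE$. If $(\tau,s)$ lies in a ball of radius $\rho$ and $b_2$ in a disc of radius $T\rho$, then $u$ lies in a box of volume $T^2\rho^3$. Thus $O(\rho^{c_0-3})$ such boxes contain all the invariants of $J^\cE$. Each weight is $\lesssim T^{-2}\sigma^{-1}$, so \eqref{count} bounds the total by
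$$\lesssim\sigma^{-1}\rho^{c_0}(1+\rho^{-3}T^{-2/3})\ll\sigma^{-1}\rho^{c_0}.$$
Taking the better of the two bounds, we find that the terms with $F\ne0$ contribute $\lesssim\rho^{c_0/4}+T^{-1/12}$.

\subsection{Treatment of the terms with $F=0$}
Here $|u_1|=|u_3|=U\le T\alpha$ and $\mathbf T$ has rank two. So $\gamma=y_1\theta_1+y_2\theta_2$, where $y_1,y_2\in\cO$ are independent and $\theta_1,\theta_2$ is a reduced basis of a primitive sublattice $\Lambda\subset\fo$. Restrict the covolume of $\Lambda$ to a dyadic range $M$. The product of the Euclidean lengths of $y_1$ and $y_2$ is then $\ll Z^2/M$. We count in two ways.

The lattice $\Lambda$ is determined by the non-zero element $\xi=\sqrt{d_E}(\theta_1'\theta_2''-\theta_1''\theta_2')\in\fo$, whose conjugates are $\ll M$. We have
$$d_E\,\fd=\big(\langle y_1,y_2\rangle^2-4\nr y_1\nr y_2\big)\,\xi^2.$$
Since $\fd$ is a unit at $\fp_1$, the integer in brackets is prime to $p$. At $\fp_2$ we therefore have $|\xi|^2=|u_2^2-4|\le\alpha^2$, which leaves $\ll M^3\alpha$ lattices. As $\theta_2/\theta_1$ is cubic, $\theta_1^2,\theta_1\theta_2,\theta_2^2$ are linearly independent over $\Q$. So $\nu$ determines the Gram matrix of $y_1,y_2$, and Lemma~\ref{gram} gives $\lesssim M^2Z^2\alpha$ elements $\gamma$.

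Alternatively, there are $\lesssim(Z^2/M)^4$ pairs $y_1,y_2$. For each pair, $\bar y_1\gamma$ is an integer of the CM field $E(\bar y_1y_2)$ with known relative norm. This gives $\lesssim Z^8/M^4$ elements $\gamma$.

The smaller of the two bounds is at most $(M^2Z^2\alpha)^{2/3}(Z^8/M^4)^{1/3}\lesssim U^{4/3}\alpha^{2/3}$. Each weight is $\lesssim T^{-1/2}(\alpha U)^{-1}$, so these terms contribute
$$\lesssim T^{-1/2}(U/\alpha)^{1/3}\le T^{-1/6}.$$
Altogether $\Sigma'(T^2\one_{J^\cE})\lesssim T^{-c_0\eta_0/4}$. With Lemmas~\ref{reduce} and~\ref{generic}, this proves Theorem~\ref{thm1}.

\section{Proof of Theorem 2}

Let $\mathcal S$ be the sum to be estimated. Let $\theta>0$ be a small absolute constant, to be fixed in \S6.3 in terms of Lemma~\ref{mix} alone. Set
$$j=\lceil16/\theta\rceil,\quad N=j^9+1,\quad d=\lceil100N/\theta\rceil,\quad e=\lfloor\theta n/(16N)\rfloor,\quad l=8e,\quad M=\lceil n/(je)\rceil.$$
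Then $M=O(1)$, and for large $n$ we have $Ml\le\theta n$ and $ed\ge5n$. Put $n_0=n-Ml$. The constant $\eta$ is chosen last, small in terms of $\theta$ and $d'$.

\subsection{Decomposition into blocks}
The group $I=h_n^{-1}J_2h_n$ consists of the elements of $K$ which are lower unipotent modulo $p$. The torsion-free group $\Gamma$ acts freely on $I\backslash\SL_2(\Q_p)$ with finitely many orbits. Let $Ig_a$ represent them, and call $a$ a \emph{state}.

For $k\in K$ and even $i$, there is a unique $\gamma\in\gamma_0\Gamma$ such that $\xi_i(k)=h_i^{-1}k^{-1}\gamma_2$ lies in one of the sets $Ig_a$. Let $a_i(k)$ be this state and let $x_i(k)=(k^{-1}\gamma_1,k^{-1}\gamma_3)\in\cK$. Define $a_i'$ and $x_i'$ in the same way with $\gamma_0=1$. Then
$$\mathcal S=\int_K\int_K\one_{a_n(k)=a_n'(k')}\,W\big(x_n(k)x_n'(k')^{-1}\big)\,dk\,dk'.$$

Replace $k$ by $k\,\bn(p^{n_0}\zeta)$ and average over
$$\zeta=\zeta_1+p^l\zeta_2+\dots+p^{(M-1)l}\zeta_M+p^{Ml}\zeta_*,\qquad0\le\zeta_i<p^l,\quad\zeta_*\in\Z_p.$$
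For any $\xi\in Ig_a$, the cosets $Ih_l^{-1}\bn(-\zeta_i)\xi$ are precisely the $p^l$ cosets in $Ih_l^{-1}Ig_a$. Each of them is $Ig_{a'}\beta_2^{-1}$ for a unique state $a'$ and a unique $\beta\in\Gamma$, and $\|\beta_2\|\ll p^{l/2}$. So the digits $\zeta_i$ generate a Markov chain of states and blocks $\beta^{(1)},\dots,\beta^{(M)}\in\Gamma$.

We identify the blocks with their images in $\cK$, and write $\xi=\xi_{n_0}(k)$, $x=x_{n_0}(k)$ and $y=x_n'(k')^{-1}$. The argument of $W$ becomes
$$\bn(-p^{n_0}\zeta)\,x\,\beta^{(1)}\cdots\beta^{(M)}\,y.$$
The digits $\zeta_i$ are determined by the chain and the coset $K(Ml)\xi$. By Taylor expansion, removing the factor $\bn(-p^{n_0}\zeta)$ changes $\lambda\Phi$ modulo $\Z_p$ by $\lambda p^{n_0}\zeta$ times a first derivative of $\Phi$. Here $|\lambda p^{n_0}|\ll T^\theta$.

Now fix $\zeta_*$, all the states, and the classes of the blocks modulo $p^e$. The blocks become independent of one another and of $(k,k')$, and $\beta^{(i)}$ is uniformly distributed on some set $S_i$. At each step there are $p^{8e}$ choices and $O(p^{6e})$ classes. So, apart from an event of probability $O(p^{-e})$, every $S_i$ has at least $p^e$ elements. It therefore suffices to bound the mean $\EE F_0$, over $k$, $k'$ and such blocks, of
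$$F_0=w_0\,\psi\big(\lambda\Phi(x\beta^{(1)}\cdots\beta^{(M)}y)\big).$$
The factor $w_0$ is \emph{slowly varying}. By this we mean that it is bounded by $1$, it vanishes unless the argument of $\Phi$ lies in $\cB$, and for fixed blocks it depends only on $a_n'(k')$ and on $\xi,x,y$ modulo a principal congruence subgroup of level $\asymp T^{2\theta}$.

\subsection{Differencing}
For a finitely supported integer valued measure $\mu$ on $\cK$, put $\|\mu\|=\sup_P|\mu(P)|$, with $P$ as in the definition of the norm on $\mathfrak U$. This norm is translation invariant and submultiplicative under convolution. If $\mu$ is supported in $K(e)^2$, Taylor expansion gives a $D\in\mathfrak U$ of order at most $d$ with
\begin{equation}\label{taylor}
\|\mu-D\|\le p^{-ed}\le T^{-5}.
\end{equation}
The algebra $\mathfrak U$ has no zero divisors. By compactness, $\|DD'\|\gg\|D\|\|D'\|$ for operators of order at most $d$. Consequently
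\begin{equation}\label{mult}
\|\mu*\mu'\|\asymp\|\mu\|\|\mu'\|
\end{equation}
whenever $\mu$ and $\mu'$ are each supported in a coset of $K(e)^2$ and have norm at least $T^{-1}$.

\begin{lemma}\label{diff}
Let $F(v,\beta)$ be bounded by $1$, where $v$ lies in a probability space and $\beta$ is uniform on $S_i$. There is a measure $\mu_i=\sum_{a\le N}(\delta_{\beta_a}-\delta_{\beta_a'})$, with $\beta_a,\beta_a'\in S_i$, such that
$$T^{-\theta/2}\ll\|\mu_i\|\le p^{-je},\qquad
|\EE F|^{2N}\le\Big|\EE_v\prod_{a\le N}F(v,\beta_a)\overline{F(v,\beta_a')}\Big|+O(p^{-e}).$$
\end{lemma}
\begin{proof}
Sort the $N$-tuples from $S_i$ by the sums $\sum_aP(\beta_a)$ modulo $p^{je}$, where $P$ runs over the monomials of degree less than $j$ in the eight entries. There are at most $p^{j^9e}$ classes. By H\"older's inequality, followed by Cauchy--Schwarz over the classes,
$$|\EE F|^{2N}\le\EE_{\text{class}}\ \EE_{(\beta_a),(\beta_a')\in\text{class}}\ \EE_v\prod_aF(v,\beta_a)\overline{F(v,\beta_a')},$$
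where each class is weighted by its size. The two tuples are permutations of each other with probability at most $N!\,p^{j^9e}|S_i|^{-N}\ll p^{-e}$. Among the remaining pairs choose one for which the inner mean is largest in absolute value. Then $\mu_i\ne0$.

All elements of $S_i$ are congruent modulo $p^e$. Expanding a polynomial about one of them gives $\|\mu_i\|\le p^{-je}$. For distinct $\beta,\beta'\in S_i$, the element $\nr(\beta-\beta')$ is non-zero, bounded at infinity, integral away from $\fp_2$, and $\ll p^l$ at $\fp_2$. By the product formula, $\beta$ and $\beta'$ are at distance $\gg p^{-l/2}$ in $\cK$. Testing $\mu_i$ against a product of fewer than $2N$ linear polynomials, which vanishes at all but one point of its support, gives $\|\mu_i\|\gg p^{-Nl}\ge T^{-\theta/2}$.
\end{proof}

Apply Lemma~\ref{diff} to the first block, then to the second block in the resulting product, and so on. After $i$ steps the integrand is
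$$F_i=w_i\,\psi\Big(\lambda\sum_g\mu(g)\,\Phi\big(xg\beta^{(i+1)}\cdots\beta^{(M)}y\big)\Big),\qquad\mu=\mu_1*\dots*\mu_i,$$
where $w_i$ is slowly varying, and $|\EE F_{i-1}|^{2N}\le|\EE F_i|+O(p^{-e})$.

After $M$ steps we would have $\|\mu\|\le T^{-1}$. We stop at the first $i$ for which $\|\mu\|\le T^{-1+6\theta}$. By \eqref{mult} and the lower bound in Lemma~\ref{diff},
\begin{equation}\label{window}
T^{-1+5\theta}\le\|\mu\|\le T^{-1+6\theta}.
\end{equation}
Fix the remaining blocks so as to maximize the absolute value of the mean. Since $i$ and $N$ are bounded, it suffices to save a power of $T$ in
\begin{equation}\label{last}
\int_K\int_Kw\,\psi(\lambda\Psi(x,y))\,dk\,dk',\qquad\Psi(x,y)=\sum_g\mu(g)\,\Phi(xgg_0y).
\end{equation}
Here $w$ is slowly varying, $g_0\in\cK$ is fixed, and $\mu$ has been translated so that it is supported in $K(e)^2$.

\subsection{Application of equidistribution}
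Approximate $\mu$ by $D$ as in \eqref{taylor}. Up to a negligible error, differentiating $\Psi$ on the right of $x$ and on the left of $g_0y$ gives the quantities in \eqref{nondeg}, with all three operators conjugated by $g_0y$. So at every point with $xg_0y\in\cB$, the Taylor coefficients of $\Psi$ of degree $i$ are $\ll\varrho^{-d-i}\|\mu\|$, and one coefficient of degree between $1$ and $2d'$ is $\gg\varrho\|\mu\|$.

By the upper bounds here and in \eqref{window}, the integrand of \eqref{last} depends on $\xi,x,y$ only modulo a congruence subgroup of level $\asymp T^{7\theta}$. We apply Lemma~\ref{mix} in $k$ and in $k'$. The error is $O(T^{7C\theta-\vartheta(1-\theta)})$, and we fix $\theta$ so that this is $O(T^{-\vartheta/2})$. In the main term, $x$ and $y$ are Haar distributed on $\cK$, independently of each other, of $\xi$ and of $a_n'(k')$.

On each ball of radius $\varrho^{d+2d'+3}$, some first partial derivative of $\Psi$ has Gauss norm $\ge\varrho^{O(1)}\|\mu\|$, attained only in degrees less than $2d'$. If $\eta$ is small, Lemma~\ref{sublevel} shows that
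$$|\nabla\Psi|\ge T^{-\theta}\|\mu\|$$
outside a set of measure $O(T^{-c})$, where $c>0$ depends only on $d'$.

Consider a ball of radius $\asymp T^{-2\theta}$ on which $w$ is constant and which contains a point where this inequality holds. The linear term of $\Psi$ dominates on the ball, so $\Psi$ is uniformly distributed in a disc of radius $\gg T^{-3\theta}\|\mu\|\ge T^{-1+2\theta}$. Since $|\lambda|\asymp T$, the integral of $\psi(\lambda\Psi)$ over the ball vanishes. Hence \eqref{last} is $O(T^{-\vartheta/2}+T^{-c})$, and $\mathcal S\ll T^{-\eta}$ once $\eta$ is small enough in terms of $d'$. This proves Theorem~\ref{thm2}.

\end{document}
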